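# The local Langlands correspondence for disconnected real reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kaletha conjectured a refined local Langlands correspondence for the inner forms of a quasi-split disconnected reductive group $G\rtimes A$. Over $\mathbb R$ it was known for tori and for discrete parameters. We prove it for all parameters: the parametrization of packets, the tempered character identities, and the Whittaker normalization. The main tool is Ducloux's method of regularizing a singular parameter without losing its symmetries, which we apply on the dual group.

## 1. Introduction

Let $G$ be a quasi-split connected reductive $\mathbb R$-group with a pinning $(T_0,B_0,\{X_\alpha\})$. Let $A$ be a finite group acting on $G$ and preserving the pinning. The pinning and $\psi(y)=e^{2\pi iy}$ define a Whittaker datum $\mathfrak w$.

Fix a finite $\mathbb R$-subgroup $Z\subset Z(G)^A$. Write $Z^1(G)$ and $H^1(G)$ for the sets of rigid cocycles and classes realized by $Z$ [K1]. A cocycle $z$ defines an inner form $\tilde G_z$ of $\tilde G=G\rtimes A$, with
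$$1\to G_z(\mathbb R)\to \tilde G_z(\mathbb R)\to A_z\to 1,$$
where $A_z$ is the stabilizer of $[z]$. Let $e(G_z)$ be the Kottwitz sign, and let $\hat{\bar G}$ be the dual group of $G/Z$.

For a Langlands parameter $\varphi:W_{\mathbb R}\to{}^LG$, let $\tilde S_\varphi\subset\hat{\bar G}\rtimes A$ be the preimage of the centralizer of $\varphi$ in $\hat G\rtimes A$. Let $A_\varphi$ be its image in $A$. Let $S_\varphi$ and $\tilde S_{\varphi,z}$ be its parts over $1$ and over $A_z$.

The correspondence for connected groups gives a packet $\Pi_\varphi(G_z)$ and an injection $\pi\mapsto r_\pi$ into the characters of $\pi_0(S_\varphi)$. Let $\Pi_\varphi(\tilde G_z)$ be the set of irreducible admissible representations of $\tilde G_z(\mathbb R)$ whose restriction meets $\Pi_\varphi(G_z)$.

If $\varphi$ is tempered, a semisimple $s\in\tilde S_{\varphi,z}$ over $a^{-1}$ defines a twisted endoscopic group and a stable character on it. Let $D_z(\varphi,s)$ be the normalized transfer of that character (§2.1). It is a function on the coset of $\tilde G_z(\mathbb R)$ over $a$, and we extend it by zero.

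**Main Theorem.**

**(a)** For every $\varphi$ there is a bijection $\tilde\pi\mapsto r_{\tilde\pi}$ from $\Pi_\varphi(\tilde G_z)$ onto the set of irreducible representations of $\pi_0(\tilde S_{\varphi,z})$ that contain some $r_\pi$, $\pi\in\Pi_\varphi(G_z)$. The multiplicity of $\pi$ in $\tilde\pi$ equals that of $r_\pi$ in $r_{\tilde\pi}$.

**(b)** If $\varphi$ is tempered and $s\in\tilde S_{\varphi,z}$ is semisimple, then for strongly regular $\delta$,
$$e(G_z)\sum_{\tilde\pi\in\Pi_\varphi(\tilde G_z)}\operatorname{tr}r_{\tilde\pi}(s)\,\Theta_{\tilde\pi}(\delta)=\sum_{c\in\tilde G_z(\mathbb R)/G_z(\mathbb R)}D_z(\varphi,s)(c\delta c^{-1}).$$
These identities determine the bijection.

**(c)** Let $\varphi$ be tempered and $z=1$. Extend the $\mathfrak w$-generic member of $\Pi_\varphi(G)$ to $G(\mathbb R)\rtimes A_\varphi$ so that $A_\varphi$ fixes its Whittaker functional. The induced representation of $\tilde G(\mathbb R)$ corresponds to the trivial representation of $\pi_0(\tilde S_\varphi)$.

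This is the real case of Kaletha's conjecture [K2, Conjecture 7.2.1].

**Previous results.** The case $A=1$ is due to Langlands and Shelstad [S1, S2], and to Kaletha [K1] in the rigid formulation. Kaletha proved the conjecture when $G$ is a torus [K2, §8]. Kaletha and Mezo [KM] proved it for discrete real parameters. There, part (c) is a theorem of Davis, proved using $D$-modules in the appendix to [KM]. On a single coset, Mezo [Me] and Mœglin–Waldspurger [MW, IV] established tempered spectral transfer, but did not identify the coefficients with traces of representations of $\pi_0(\tilde S_{\varphi,z})$.

**What is new.** We remove the discreteness hypothesis, allowing any Cartan subgroup, singular infinitesimal character and nonabelian $A$. Our proof of (c) does not use Davis's theorem, so it is new even for discrete parameters.

**Method.** Ducloux [Dc, Lemma 1.4] enriches a singular linear form by chambers and deforms it to a regular form with the same stabilizer. He recovers the singular representation by Zuckerman translation on a disconnected Levi subgroup, followed by parabolic induction [Dc, §§11–13].

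In §3 we regularize $\varphi$ in this way, retaining every component of $\tilde S_\varphi$. A single torus then serves all cosets and all endoscopic elements. The regular case (§§4–6) follows the strategy of [KM], with fundamental series in place of discrete series. Translation and induction then give (a) and (b). Part (c) is reduced in §8 to two integrals on $SL_2$.

## 2. Preliminaries

Write $\sigma$ for complex conjugation, $W_{\mathbb R}=\mathbb C^\times\cup j\mathbb C^\times$, and $[y]=y/|y|$. Weyl groups are denoted by $\Omega$. For a strongly regular $\delta$, let $T_\delta$ be the unique maximal torus belonging to a $\delta$-stable Borel pair, and put
$$\Theta^\flat(\delta)=|\det(1-\delta\mid\mathfrak g/\mathfrak t_\delta)|^{1/2}\,\Theta(\delta).$$

### 2.1 Transfer

Given tempered $\varphi$ and semisimple $s\in\tilde S_{\varphi,z}$ over $a^{-1}$, put $\hat H=\mathrm{Cent}(s,\hat G)^\circ$ and $\mathcal H=\hat H\varphi(W_{\mathbb R})$. Choose a $z$-extension $H_1\to H$ and an embedding $\mathcal H\to{}^LH_1$ for which the resulting parameter $\varphi_1$ is tempered.

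A *stable character* means a stable virtual character of $H_1(\mathbb R)$ with the central character on $\ker(H_1\to H)(\mathbb R)$ prescribed by this embedding. Its transfer is
$$\mathrm{Tr}(\Theta)^\flat(\delta)=\sum_\gamma\Delta(\gamma_1,\delta)\,\Theta^\flat(\gamma_1),\qquad \Delta=\epsilon\,\Delta_I^{-1}\Delta_{II}\Delta_{III}^{-1}.\tag{1}$$
The sum is over stable classes of norms $\gamma\in H(\mathbb R)$ of $\delta$, and $\gamma_1$ lifts $\gamma$. The factors are those of [KS1, KS2], normalized in [K2, §§4–5] and recalled in §5. The factor $\Delta_{IV}$ is absorbed in $\flat$.

Put $D_z(\varphi,s)=\mathrm{Tr}(S\Theta_{\varphi_1})$. It is independent of the choices concerning $H_1$, and invariant under conjugation of $(\varphi,s)$ by $\hat{\bar G}$. We use two known results.

**(T1)** If $s\in S_\varphi$, then $D_z(\varphi,s)=e(G_z)\sum_\pi r_\pi(s)\Theta_\pi$. The packet $\Pi_\varphi(G)$ has exactly one $\mathfrak w$-generic member, and for it $r_\pi=1$ [S2; K1, §5.6].

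**(T2)** Transfer sends stable characters to finite combinations of twisted characters. It preserves temperedness and is compatible with infinitesimal characters [MW, I.2.8, IV.3.3]. Nonelliptic data reduce to elliptic data by the next lemma.

For a standard Levi subgroup $L$, the map $H^1(L)\to H^1(G)$ is injective, by conjugacy of rational parabolic pairs. Also $e(L_z)=e(G_z)$ [Ko].

**Lemma 1.** Let $C\subset\hat H$ be a torus whose centralizer $\mathcal H_C$ in $\mathcal H$ surjects onto $W_{\mathbb R}$. After conjugation, $\mathrm{Cent}(C,\hat G)$ is dual to an $a$-stable standard Levi subgroup $L$, and $(s,\mathcal H_C)$ is an endoscopic datum for $L$ whose group $H_L$ is a Levi subgroup of $H$. If $z\in Z^1(L)$, then
$$\mathrm{Tr}\circ\mathrm{Ind}_{H_L}^H=\mathrm{Ind}_L^G\circ\mathrm{Tr}^L.$$
If $[z]$ does not come from $L$, the left side is zero.

*Proof.* A generic cocharacter of $C$ defines a parabolic subgroup normalized by $s$ and $\mathcal H_C$. Making it standard gives the first assertion. Let $LU$ be the corresponding parabolic subgroup of $G$.

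For tori in $L$, use Borel subgroups contained in $LU$ and trivial $\chi$-data outside $L$. Then roots outside $L$ contribute nothing to $\Delta_{II}$. The splitting invariant, the $L$-embeddings and $\epsilon$ are those of $L$. So the two transfer factors agree.

By the formula for induced characters, the left side at $\delta$ is a sum over stable classes $\gamma$ in $H_L(\mathbb R)$ that are $G$-norms of $\delta$. For each such $\gamma$ there are an $a$-admissible maximal $\mathbb R$-torus $T'\subset L$ and $g\in G(\mathbb C)$ such that $g^{-1}\delta g\in T'\rtimes a$ lies over $\gamma$. Here $g$ is unique modulo $T'$, and $g^{-1}z\sigma(g)\in Z^1(T')$. Hence $[z]$ comes from $L$.

If $z\in Z^1(L)$, injectivity of $H^1(L)\to H^1(G)$ shows that $\gamma$ is an $L$-norm of exactly one $L_z(\mathbb R)$-class in the $G_z(\mathbb R)$-class of $\delta$. Regrouping by these classes gives the right side. ∎

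The next argument is standard in Arthur's work on connected groups.

**Lemma 2.** $D_z(\varphi,s)$ depends only on the image of $s$ in $\pi_0(\tilde S_\varphi)$.

*Proof.* Let $s,s'$ be semisimple elements of one component. Conjugating them by $S_\varphi^\circ$, we may assume that they normalize the same Borel pair of $S_\varphi^\circ$ [St, 7.5]. Conjugating further by its torus $T'$, we get $s'=ts$ with $t\in C=(T'^{\,s})^\circ$.

Apply Lemma 1 to the image of $C$. For $L$, the elements $s$ and $ts$ give the same endoscopic group, and $t\in Z(\hat{\bar L})^{\sigma,\circ}$. Only $\Delta_{III}$ can change, and it changes by a Tate–Nakayama pairing with $t$. That pairing is trivial on identity components. ∎

### 2.2 Fundamental series

Let $\mathbf M$ be the group of real points of an algebraic group with reductive identity component $M$. Call a Borel subgroup $B\subset M_{\mathbb C}$ *fundamental* if $\sigma B$ is opposite to $B$. Call a strongly regular element *fundamental* if it normalizes such a subgroup.

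Put $T=B\cap\sigma B$. Let $\mathfrak n$ be the nilradical of $\mathfrak b$, and $\rho$ the half sum of its roots. Choose a Cartan decomposition $\mathfrak m=\mathfrak k\oplus\mathfrak p$ preserving $B$, and put $q(M)=\dim(\mathfrak n\cap\mathfrak p)$.

Let $\mathbf T$ be the normalizer of $B$ in $\mathbf M$, and assume $\mathbf M=M(\mathbb R)\mathbf T$. Let $\tau$ be a unitary character of $\mathbf T$ such that $\lambda=d\tau+\rho$ is real and positive on positive coroots. Duflo [Df] constructs a representation $I(B,\tau)$ of $\mathbf M$ with the following properties.

**(F1)** It is tempered, irreducible on $M(\mathbb R)$, and has infinitesimal character $\lambda$. For $\mathbf M=M(\mathbb R)$, conjugacy classes of pairs $(B,\tau)$ classify the irreducible tempered representations whose infinitesimal character is regular and real on coroots [Dc, Theorem 9.6].

**(F2)** Its lowest $K$-type contains a highest weight vector $v$ on which $K\cap\mathbf T$ acts by $\tau\cdot\det(\,\cdot\mid\mathfrak n\cap\mathfrak p)$. Indeed, Duflo's homological normalization [Dc, Proposition 8.1] identifies $I(B,\tau)$ with the cohomologically induced module, by [KV, Proposition 8.11]. Its bottom layer is described in [KV, V.6].

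**(F3)** For fundamental $\delta$,
$$\Theta^\flat_{I(B,\tau)}(\delta)=(-1)^{q(M)}\sum_{\substack{m\in M(\mathbb R)/T(\mathbb R)\\ d=m^{-1}\delta m\in\mathbf T}}\tau(d)\,[\det(1-d\mid\mathfrak n)].\tag{2}$$

This is Bouaziz's formula [Bo, Theorem 5.5.3]. To obtain this form, apply [Dc, Theorem 10.2 and Proposition 4.3(b)] at a regular elliptic element. Each term is
$$(-1)^{\dim(\mathfrak n\cap\mathfrak k)}\frac{\tau(d)\det(d\mid\mathfrak n)}{\det(1-d\mid\mathfrak n)}=\frac{(-1)^{q(M)}\tau(d)}{\det(1-d^{-1}\mid\mathfrak n)},$$
and the last denominator is the complex conjugate of $\det(1-d\mid\mathfrak n)$. The same theorem covers every $\delta$ with regular elliptic part. The general case follows by continuity, after multiplying $\delta$ by $2\rho^\vee(e^{i\vartheta})$ for small $\vartheta$.

**Lemma 3.** Fix a coset of $M(\mathbb R)$ and a regular infinitesimal character that is real on coroots. Consider the irreducible tempered representations with this infinitesimal character that are stable under the coset. Their twisted characters are linearly independent on the fundamental elements.

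*Proof.* Each twisted character is given by (2), for a pair $(B,\tau)$ extended to the group generated by the coset. Consider a linear relation near an element $\delta$ normalizing $B$.

As a function of $\delta\exp X$, with $X\in\mathfrak t^\delta(\mathbb R)$, the term belonging to a Borel subgroup $B'$ is a multiple of $e^{\lambda_{B'}(X)}$. Here $\lambda_{B'}$ is the $B'$-dominant representative of the infinitesimal character. These forms are $\delta$-invariant and distinct, so they remain distinct on $\mathfrak t^\delta$. The terms belonging to $B$ therefore cancel among themselves. They involve distinct characters of $T(\mathbb R)$, so their coefficients vanish. ∎

### 2.3 Their parameters

Let $M$ be quasi-split and $(T,B)$ fundamental. Use $B$ to identify $\hat T$ with the pinned torus of $\hat M$. Define $\xi_M:{}^LT\to{}^LM$ to be the identity on $\hat T$, with
$$\xi_M(y)=[y]^{2\rho}\rtimes y\quad(y\in\mathbb C^\times),\qquad \xi_M(j)=n(w_0)\rtimes j,$$
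where $n(w_0)$ is the Tits lift of the longest Weyl element.

Up to $\hat T$-conjugacy, this is the embedding of [LS, §§2.5–2.6] for the $\chi$-data $\chi_\beta=[\,\cdot\,]$, $\beta>0$. Indeed, an imaginary root contributes $[y]^\beta$ at $y$ and $1$ at $j$. A pair $\{\beta,-\sigma\beta\}$ of positive complex roots contributes $[y]^{\beta-\sigma\beta}$ at $y$ and $(-1)^{\beta+\sigma\beta}$ at $j$. The last factor is removed by conjugation with $(-1)^\beta$.

Let $\varphi=\xi_M\circ\varphi_T$ be tempered, and let $\chi$ be the character with parameter $\varphi_T$. Suppose that $\lambda=d\chi+\rho$ is real and nonnegative on positive coroots.

**(S1)** If $\lambda$ is regular, then for strongly regular $\gamma\in T(\mathbb R)$,
$$S\Theta_\varphi^\flat(\gamma)=(-1)^{q(M)}\sum_{w\in\Omega^\sigma}\chi(w\gamma)\,[\det(1-w\gamma\mid\mathfrak n)].$$

**(S2)** Let $\nu\in X^*(T)$ be strictly dominant, with $\sigma\nu=-\nu$. Then $S\Theta_\varphi$ is the member at $\lambda$ of the coherent family through the stable character attached to $\chi\nu$.

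For elliptic $T$, (S1) is Harish-Chandra's formula for Langlands's packet; see [AK]. In that case (S2) says that the packet consists of the nonzero limits of discrete series [S1, Theorem 4.3.2; S3, §5.7], which are pairwise inequivalent [KZ, Theorem 1.1].

The general case follows by induction from the centralizer $L$ of the split part of $T$. Changing to trivial $\chi$-data on complex roots replaces $\chi$ by $\chi\prod[\beta]$, with one factor for each pair. This agrees with (S1), because $[(1-\beta)(1-\bar\beta^{-1})]=-[\beta]$ and there are $q(M)-q(L)$ pairs. Coherent continuation commutes with induction.

## 3. Regularizing the parameter

Until §9, $\varphi$ is tempered.

**Proposition 4.** After conjugating $\varphi$, there is an $A_\varphi$-stable standard parabolic subgroup $MU$ of $G$ such that:

1. $\varphi=\xi_M\circ\varphi_T$, with $\lambda$ real and nonnegative on the positive coroots of $M$;
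2. $N=\tilde S_\varphi\cap(\hat{\bar T}\rtimes A)$ meets every component of $\tilde S_\varphi$.

*Proof.* The centralizer $J$ of $\varphi(\mathbb C^\times)$ in $\hat G$ is connected and reductive. The automorphism $\theta=\mathrm{Ad}\,\varphi(j)$ of $J$ satisfies $\theta^2=1$, and $S_\varphi$ is the preimage of $J^\theta$.

Choose $B'$ in the unique open $J^{\theta,\circ}$-orbit on the flag variety of $J$. Choose a $\theta$-stable maximal torus $T'\subset B'$. Any two such tori are conjugate under the $\theta$-fixed points of the unipotent radical of $B'\cap\theta B'$, which form a connected group. So all these pairs $(T',B')$ are conjugate under $S_\varphi^\circ$. Hence the stabilizer $N'$ of the pair in $\tilde S_\varphi$ meets every component.

Every $B'$-positive root $\alpha$ satisfies $\theta\alpha=\alpha$ or $\theta\alpha<0$. Otherwise $X_\alpha-\theta X_\alpha$ would be a nonzero vector orthogonal to $\mathfrak j^\theta+\mathfrak b'$, and this sum equals $\mathfrak j$ because the orbit is open.

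Write the $\hat G$-component of $\varphi(y)$ as $|y|^{i\nu}[y]^\mu$, with $\nu,\mu\in X_*(T')_{\mathbb R}$. Then $\theta\nu=\nu$ and $\theta\mu=-\mu$. Let $\nu'$ be the sum of the coroots of the positive $\theta$-fixed roots of $J$. It is $\theta$-fixed, and it pairs nontrivially with every $\theta$-fixed root of $J$.

Order the roots of $(\hat G,T')$ lexicographically by
$$\big(\langle\alpha,\nu\rangle,\ \langle\alpha,\nu'\rangle,\ \langle\alpha,\mu\rangle\big),$$
and use $B'$ when all three numbers vanish. This positive system is $N'$-stable. Conjugate it to the pinned one. Then $N'\subset N$, which proves (2).

Let $\hat M$ be the centralizer of $\nu$ and $\nu'$. Its standard parabolic subgroup is normalized by $\varphi(j)$ and $N'$, so it is stable under $\sigma$ and $A_\varphi$.

A $\theta$-fixed root of $\hat M$ would vanish on $\mu$, $\nu$ and $\nu'$, which is impossible. Thus $\theta$ reverses the sign of every root of $\hat M$, and $\varphi(j)\in\hat T\,n(w_0)\rtimes j$. So $\varphi$ factors through $\xi_M$. Finally $\lambda=(\mu+i\nu)/2$, which proves (1). ∎

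Since $\xi_M$ is $A_\varphi$-equivariant, $N$ is the group $\tilde S_{\varphi_T}$ for the disconnected torus $T\rtimes A_\varphi$. Define
$$\varphi^\natural(y)=[y]^{4\rho}\varphi(y),\qquad\varphi^\natural(j)=\varphi(j),$$
where $\rho$ now refers to $M$. This tempered parameter for $M$ has regular infinitesimal character $\lambda+2\rho$ and corresponds to $\chi\cdot 2\rho$. It has the same group $N$. For each $s\in N$ it gives the same endoscopic datum for $M$, because $2\rho$ is fixed by $A_\varphi$.

We realize $(T,B)$ as follows. Let $\eta:SL_2\to M_{\rm sc}$ be the principal homomorphism attached to the pinning. It is defined over $\mathbb R$ and fixed by $A_\varphi$. Put
$$h=\eta\Big(\tfrac1{\sqrt2}\begin{pmatrix}1&i\\ i&1\end{pmatrix}\Big),\qquad(T,B)=h\,(T_0,B_0\cap M)\,h^{-1}.$$
This pair is fundamental and $A_\varphi$-stable.

## 4. A character of the disconnected torus

**Lemma 5.** $\kappa(a)=(-1)^{q(M)-q(M^{a,\circ})}$ equals $\det(a\mid\mathfrak n\cap\mathfrak p)$. In particular it is a character of $A_\varphi$.

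*Proof.* Choose a Cartan involution of $\mathfrak m_{\rm der}$ commuting with the compact group generated by $A_\varphi$ and the image of $PO(2)$ under $\eta$. It preserves $\mathfrak n$, which is the sum of the positive weight spaces of $SO(2)$. The other component of $PO(2)$ commutes with $A_\varphi$ and exchanges $\mathfrak n\cap\mathfrak p$ with its complex conjugate.

So the nonreal eigenvalues of $a$ on $\mathfrak n\cap\mathfrak p$ occur in conjugate pairs. The determinant is therefore $-1$ raised to the codimension of the fixed space. That fixed space has dimension $q(M^{a,\circ})$. ∎

Use the $a$-data $a_\alpha=-i$ for $\alpha>0$. The splitting invariant of [KS2, §2] is represented by
$$h\cdot 2\rho^\vee(-i)\,n(w_0)\cdot\sigma(h)^{-1},\tag{3}$$
where now $n(w_0)\in M_{\rm sc}$. This cocycle lies in the torus $T_{\rm sc}^{A_\varphi}$. Pair it with the image of $s\in N$ in the coinvariants $(\hat T_{\rm ad})_{A_\varphi}$. We get a character $\iota:\pi_0(N)\to\{\pm1\}$. By functoriality of the pairing, the factor $\Delta_I$ for $M$, $T$ and $s$ is $\iota(s)$.

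Let $x\in Z^1(T)$, $d=t\rtimes a\in(T\rtimes A_\varphi)_x(\mathbb R)$ and $s=u\rtimes a^{-1}\in N$. Regard $\varphi_T$ as a cocycle in $\hat T$. Then $(x^{-1},t)$ is a hypercocycle for $1-a:T\to T$, and $(\varphi_T^{-1},u)$ is one for the dual complex. Using the functorial pairing of [KS1, A.3] and [K2, §5], put
$$P_x(d,s)=\big\langle(x^{-1},t),(\varphi_T^{-1},u)\big\rangle^{-1}.$$
For $a=1$ this is $\chi(t)\langle x,u\rangle$. The next lemma is a form of the torus case of the conjecture, due to Kaletha and refined by Y. Luo (see [KM]).

**Lemma 6.** We have $P_x(d_1d_2,s_2s_1)=P_x(d_1,s_1)P_x(d_2,s_2)$. Moreover, $P$ is unchanged if $(x,d)$ is conjugated by an element of $T(\mathbb C)\rtimes b$ and $s$ by an element of $N$ over the same $b$.

*Proof.* Consider the complex $(1-a_1,1-a_2):T\to T\times T$ and the class $(x^{-1},(t_1,t_2))$. The two projections and the map $(t,t')\mapsto t\,a_1(t')$ send it to the classes of $d_1$, $d_2$ and $d_1d_2$.

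Pull back the three dual classes. The product of the first two is $((\varphi_T^{-1},\varphi_T^{-1}),u_1u_2)$. The third is $((\varphi_T^{-1},a_1^{-1}\varphi_T^{-1}),u_2\,a_2^{-1}(u_1))$. Let $\bar u_1$ be the image of $u_1$ in $\hat T$. Since $\partial\bar u_1=(1-a_1^{-1})\varphi_T^{-1}$, the quotient of these hypercocycles is the coboundary of $(1,\bar u_1)$. This proves the first claim.

For the second, apply functoriality to the automorphism $b$. The remaining conjugations, by $T$ and $\hat{\bar T}$, change the hypercocycles by coboundaries. ∎

Put $\mathcal N=\pi_0(N)$ and $\mathcal T=\ker(\mathcal N\to A_\varphi)$. By rigid Tate–Nakayama duality [K1, Corollary 5.4],
$$x\mapsto r_x=\iota\cdot\langle x,\cdot\rangle$$
is an $A_\varphi$-equivariant bijection from $H^1(T)$ to the characters of $\mathcal T$.

Let $A_x\subset A_\varphi$ be the stabilizer of $[x]$, and $\mathcal N_x\subset\mathcal N$ its preimage. Let $\mathbf G_x$ be the group of pairs $(\delta,n)\in\tilde G_x(\mathbb R)\times\mathcal N_x$ with the same image in $A$. Define $\mathbf M_x$ and $\mathbf T_x$ likewise. The group $\mathbf T_x$ surjects onto $A_x$. By Lemmas 5 and 6,
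$$Q_x(d,n)=\kappa(a)\,\iota(n)\,P_x(d,n^{-1})$$
is a unitary character of $\mathbf T_x$, where $a$ is the common image of $d$ and $n$. It extends $\chi\boxtimes r_x^{-1}$. The corresponding character for $\varphi^\natural$ is $Q_x^\natural(t\rtimes a,n)=t^{2\rho}Q_x(t\rtimes a,n)$.

## 5. The transfer factor

In this section $G=M$, and $s\in N$ lies over $a^{-1}$. The element $\varphi(j)$ sends the Borel pair $(\hat T^{a,\circ},\hat B\cap\hat H)$ of $\hat H$ to its opposite. So a fundamental pair $(T_H,B_H)$ of $H$ comes with an admissible $\mathbb R$-isomorphism
$$T_H\cong T/(1-a)T.$$
Let $T_1\subset H_1$ be the preimage of $T_H$. Write $\varphi_1=\xi_{H_1}\circ\varphi_{T_1}$, and let $\chi_1$ be the corresponding character of $T_1(\mathbb R)$.

**Proposition 7.** Let $\delta\in\tilde G_z(\mathbb R)$ be strongly regular. Suppose that $d=g^{-1}\delta g=t\rtimes a$ with $t\in T$, and that $x=g^{-1}z\sigma(g)\in Z^1(T)$. Let $\gamma\in T_H(\mathbb R)$ be the image of $t$. Then
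$$(-1)^{q(H)}\Delta(\gamma_1,\delta)\,\chi_1(\gamma_1)\,[\det(1-\gamma\mid\mathfrak n_H)]=(-1)^{q(M)}Q_x(d,s^{-1})\,[\det(1-d\mid\mathfrak n)].$$
The same holds for $\varphi^\natural$.

*Proof.* Use $a_\beta=-i$ and $\chi_\beta=[\,\cdot\,]$ for every positive restricted root $\beta$. We have already seen that $\Delta_I=\iota(s)$.

*The factor $\Delta_{II}$.* Every Galois orbit of restricted roots contains exactly one positive root. Let $N\alpha$ be the sum of the $a$-orbit of $\alpha$. By [KS1, §4.3], the numerator of $\Delta_{II}$ is a product over positive restricted roots. An indivisible root contributes $[(N\alpha(t)-1)/(-i)]$, and a divisible root contributes $[N\alpha(t)+1]$. The denominator is the analogous product for $H$.

The same orbits contribute $1-N\alpha(t)$ and $1+N\alpha(t)$, respectively, to $\det(1-d\mid\mathfrak n)$ [KS1, §1.3]. There are $\dim\mathfrak n^a$ positive indivisible roots. Therefore
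$$\Delta_{II}=i^{\dim\mathfrak n_H-\dim\mathfrak n^a}\,\frac{[\det(1-d\mid\mathfrak n)]}{[\det(1-\gamma\mid\mathfrak n_H)]}.$$

*The factor $\epsilon$.* For a real torus $Y$, let $m(Y)$ be the multiplicity of the sign character of $\mathrm{Gal}(\mathbb C/\mathbb R)$ in $X^*(Y)_{\mathbb C}$. Since $\epsilon(\mathrm{sgn},\psi)=i$,
$$\epsilon=i^{\,m(T_0^{a,\circ})-m(T_{0,H})},$$
where $T_{0,H}$ is the pinned torus of $H$. In any quasi-split group, the Iwasawa decomposition gives $2q=\dim\mathfrak n-m(T_0)+m(T)$. Apply this to $M^{a,\circ}$ and $H$, whose fundamental tori are isogenous. The powers of $i$ in $\epsilon\Delta_{II}$ then multiply to
$$(-1)^{q(M^{a,\circ})-q(H)}=\kappa(a)(-1)^{q(M)-q(H)}.$$

*The factor $\Delta_{III}$.* Its definition uses the Langlands–Shelstad embedding for $\hat M^{a,\circ}$, extended to ${}^LT$. By §2.3, this is $\xi_M$ with $n(w_0)$ replaced by the Tits lift in $\hat M^{a,\circ}$; the two groups have the same sum of positive coroots.

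By [KS2, §3.5], the lifts differ by $b=\prod(1/2)^\alpha$, taken over positive $\alpha$ with divisible restriction. Since $\theta(b)=b^{-1}$, conjugation by the positive square root $b^{1/2}\in\hat T^{a,\circ}$ removes the difference. So we may use $\xi_M$.

If $H_1=H$, the cocycle $a_T$ of [KS1, §4.4] is then $\varphi_T\varphi_{T_1}^{-1}$, and
$$\Delta_{III}=\langle(x^{-1},t),(a_T^{-1},u)\rangle .$$
In general, $t$ is replaced by $(t,\gamma_1)\in T\times_{T_H}T_1$, and $a_T$ by the image of $(\varphi_T,\varphi_{T_1}^{-1})$. In both cases functoriality gives
$$\Delta_{III}^{-1}=P_x(d,s)\,\chi_1(\gamma_1)^{-1}.$$
Multiplying the four factors proves the formula. ∎

## 6. The identity on one coset

Let $F$ be the irreducible algebraic representation of $M$ with lowest weight $-2\rho$. Extend it to $M\rtimes A_\varphi$ so that $A_\varphi$ fixes the lowest weight line. Following Ducloux, define a representation of $\mathbf G_x$ by
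$$\mathbf I_x=\mathrm{Ind}_{\mathbf M_xU}^{\mathbf G_x}\ \mathrm{pr}_\lambda\big(I(B,Q_x^\natural)\otimes F\big).$$
Here $\mathrm{pr}_\lambda$ projects to generalized infinitesimal character $\lambda$. It commutes with $\mathbf M_x$, because $A_\varphi$ fixes $\lambda$. The group $\mathcal T$ acts on $\mathbf I_x$ by $r_x^{-1}$.

Let $X_z\subset H^1(T)$ be the fibre over $[z]$. For $x\in X_z$, choose $g$ with $x=g^{-1}z\sigma(g)$ and transport $\mathbf I_x$ by $\mathrm{Ad}(g)$. Up to isomorphism the result depends only on $[x]$. Write $\Theta_x$ for its character and $I_x$ for its restriction to $G_z(\mathbb R)$.

**Theorem 8.** For $s\in N$ over $a^{-1}\in A_z$,
$$D_z(\varphi,s)(\delta)=e(G_z)\sum_{x\in X_z,\ ax=x}\Theta_x(\delta,s^{-1}).\tag{4}$$

*Proof.* By Lemma 1 and injectivity of $H^1(M)\to H^1(G)$, we may assume $G=M$ and $A=A_\varphi$.

*Step 1: the regular parameter.* We prove (4) for $\varphi^\natural$, with $I(B,Q_x^\natural)$ in place of $\mathbf I_x$. By (T2) and Lemma 3, it suffices to consider fundamental $\delta$.

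For a $\delta$-stable Borel subgroup $B'$, choose $g$ with $(T_\delta,B')=g(T,B)g^{-1}$. Let $\gamma(B')\in T_H(\mathbb C)$ be the image of $g^{-1}\delta g$. The group $\Omega^a$ acts simply transitively on these Borel subgroups. By strong regularity it also acts simply transitively on the points of $T_H(\mathbb C)$ corresponding to $\delta$.

Fix one fundamental $B'$; then $\gamma(B')$ is real. Its translate by $w\in\Omega^a$ is fundamental exactly when $\sigma w=w$, which is also the condition for the translated point to be real. So the norms of $\delta$ in $T_H(\mathbb R)$ correspond bijectively to the fundamental Borel subgroups normalized by $\delta$.

The centralizer of any norm of $\delta$ is isomorphic to $T_H$, hence is a fundamental torus of $H$. So every stable class of norms meets $T_H(\mathbb R)$, and it does so in a free $\Omega_H^\sigma$-orbit. Combining (1), (S1) and Proposition 7 gives
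$$D_z(\varphi^\natural,s)^\flat(\delta)=(-1)^{q(M)}\sum_{B'}Q_x^\natural(d,s^{-1})\,[\det(1-d\mid\mathfrak n)].$$
Here $B'$ runs over the fundamental $\delta$-stable Borel subgroups, with $d=g^{-1}\delta g$ and $x=g^{-1}z\sigma(g)$.

The rule $B'\mapsto[x]$ identifies the $M_z(\mathbb R)$-orbits of all fundamental Borel subgroups with $X_z$. Group the sum by these orbits. Formula (2) and the equality $e(M_z)=(-1)^{q(M)-q(M_z)}$ of [Ko] finish Step 1.

*Step 2: translation.* If $\gamma$ is a norm of $\delta$, then $\operatorname{tr}F(\delta)=F_H(\gamma)$, where
$$F_H=\sum_{\nu\in X^*(T)^a}\operatorname{tr}(a\mid F_\nu)\,e^\nu.\tag{5}$$
This sum is $\Omega^a$-invariant, so it is a linear combination of algebraic characters of $H$. By (1),
$$D_z(\varphi^\natural,s)\cdot\operatorname{tr}F=\mathrm{Tr}\big(S\Theta_{\varphi_1^\natural}\cdot F_H\big).$$

Expand the product on $H_1$ using the coherent family through $S\Theta_{\varphi_1^\natural}$. Its components by infinitesimal character are stable. By (T2), the term indexed by $\nu$ belongs to a component that transfers to infinitesimal character $\lambda+2\rho+\nu$.

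Now $2\rho+\nu$ is a sum of positive roots and $\lambda$ is dominant. On the derived algebra, therefore,
$$|\lambda+2\rho+\nu|^2\ge|\lambda|^2+|2\rho+\nu|^2.$$
So only $\nu=-2\rho$ contributes at $\lambda$. Its coefficient is $1$, and by (S2) its term is $S\Theta_{\varphi_1}$. Hence
$$\mathrm{pr}_\lambda\big(D_z(\varphi^\natural,s)\cdot\operatorname{tr}F\big)=D_z(\varphi,s).$$
Applying the same operation to the other side of Step 1 gives (4). ∎

Take $a=1$ in (4) and compare with (T1). The map $\mathcal T\to\pi_0(S_\varphi)$ is surjective by Proposition 4, and the characters $r_x$ are distinct. Fourier inversion on $\mathcal T$ gives the following.

**Corollary 9.** The map $x\mapsto I_x$ is a bijection from $X_z^0=\{x\in X_z:I_x\ne0\}$ to $\Pi_\varphi(G_z)$. The character $r_x$ is the pullback of $r_{I_x}$.

For $x\in X_z^0$, the kernel of $\mathcal N\to\pi_0(\tilde S_\varphi)$ therefore acts trivially on $\mathbf I_x$. By Lemma 2 and Proposition 4, identity (4) holds for every semisimple $s\in\tilde S_{\varphi,z}$.

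## 7. Proof of (a) and (b) for tempered parameters

Let $c\in\tilde G_z(\mathbb R)$ lie over $b\in A_z$. Conjugation by $c$ carries $\Pi_\varphi(G_z)$ to $\Pi_{b\varphi}(G_z)$, since Langlands's construction is compatible with isomorphisms. If $b\in A_\varphi$ and $n\in\mathcal N$ lies over $b$, Lemma 6 shows that $(c,n)$ carries $\mathbf I_x$ to $\mathbf I_{bx}$.

So for $x\in X_z^0$, the stabilizers of $I_x$ in $\tilde G_z(\mathbb R)$ and of $r_x$ in $\pi_0(\tilde S_{\varphi,z})$ are the preimages of $A_x$. Call them $\tilde G(x)$ and $\mathcal S(x)$.

Let $r$ be an irreducible representation of $\mathcal S(x)$ lying over $r_x$. Then $\mathbf I_x\otimes r$ is trivial on $\mathcal T$, so it is a representation of $\tilde G(x)$. By Clifford theory, every irreducible representation of $\tilde G(x)$ over $I_x$ arises in this way, from a unique $r$. Clifford theory also shows that
$$\mathrm{Ind}_{\tilde G(x)}^{\tilde G_z(\mathbb R)}(\mathbf I_x\otimes r)\ \longleftrightarrow\ \mathrm{Ind}_{\mathcal S(x)}^{\pi_0(\tilde S_{\varphi,z})}r$$
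is a bijection: both sides are classified by the pairs $(x,r)$ modulo $A_\varphi\cap A_z$. The multiplicities of $I_x$ and $r_x$ both equal $\dim r$. This proves (a).

For (b), expand the two induced characters and use the equivariance of $\mathbf I_x$. The left side of (b) becomes
$$e(G_z)\sum_{x\in X_z^0,\ ax=x}\ \sum_{c\in\tilde G(x)\backslash\tilde G_z(\mathbb R)}\ \sum_r\operatorname{tr}r(s)\,\Theta_{\mathbf I_x\otimes r}(c\delta c^{-1}),\tag{6}$$
with characters extended by zero. Column orthogonality for the representations over $r_x$ reads
$$\sum_r\operatorname{tr}r(s)\operatorname{tr}r(n)=\sum_{\substack{m\in\mathcal S(x)/\pi_0(S_\varphi)\\ mnm^{-1}s\in\pi_0(S_\varphi)}}r_x(mnm^{-1}s).$$

Multiply this by $\Theta_x(\delta',n)$, where $\delta'\in\tilde G(x)$ has the same image in $A$ as $n$. For each $m$ choose $c'\in\tilde G(x)$ with the same image in $A$ as $m$. Then
$$r_x(mnm^{-1}s)\,\Theta_x(\delta',n)=\Theta_x(c'\delta'c'^{-1},s^{-1}).$$
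So the innermost sum of (6), at $\delta'=c\delta c^{-1}$, equals
$$\sum_{c'\in\tilde G(x)/G_z(\mathbb R)}\Theta_x(c'\delta'c'^{-1},s^{-1}).$$
Combining the sums over $c$ and $c'$ and applying (4) gives (b). Uniqueness follows from linear independence of characters. ∎

## 8. The Whittaker normalization

Let $z=1$ and fix $a\in A_\varphi$. For a Casselman–Wallach representation $V$ of $G(\mathbb R)\rtimes\langle a\rangle$, let $\mathrm{wh}(V)$ be the trace of $\ell\mapsto\ell\circ a$ on the finite-dimensional space of continuous Whittaker functionals. It has three properties.

**(W1)** It defines a linear functional on the span of the twisted characters. This follows from exactness of the Whittaker functor [CHM] and linear independence of twisted characters.

**(W2)** For an algebraic representation $E$ of $G\rtimes\langle a\rangle$, we have $\mathrm{wh}(V\otimes E)=\mathrm{wh}(V)\operatorname{tr}E(a)$. To see this, filter $E$ by $a$-stable subspaces so that the unipotent radical of $B_0$ acts trivially on the quotients. Then use the vanishing of higher Whittaker cohomology [CHM].

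**(W3)** It is preserved by induction from an $a$-stable standard Levi subgroup. Indeed, the holomorphically continued Jacquet integral is an isomorphism of Whittaker spaces [W, Chapter 15; CHM]. Realize the induction from the opposite parabolic subgroup. The integral is then $\int_U\ell(\phi(u))\psi(u)^{-1}du$, which commutes with $a$.

Let $x_0$ be the class with $r_{x_0}=1$. By (T1), $I_{x_0}$ is the unique generic member of the packet. The representation $\mathbf I_{x_0}$ extends it to $G(\mathbb R)\rtimes A_\varphi$. By (4),
$$\omega(\varphi,a):=\mathrm{wh}\big(D_1(\varphi,s)\big)$$
is the eigenvalue of $a$ on its Whittaker functional. It has absolute value $1$, and is independent of the choice of $s$ over $a^{-1}$. Part (c) is therefore the following statement.

**Theorem 10.** $\omega(\varphi,a)=1$.

*Proof.* We use induction on $\dim G$. Choose $s\in N$ and put $f=\mathrm{wh}\circ\mathrm{Tr}$.

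*Step 1: induced characters.* Suppose that a noncentral torus of $\hat G$ centralizes both $\varphi$ and $s$. Then Lemma 1, (W3) and induction give the result. So we may assume that $M=G$ and that $C=(\hat T^a)^{\theta,\circ}$ is central. In particular $T_H$ is elliptic in $H$.

The same argument shows that $f=1$ on every stable standard character induced from a proper Levi subgroup $H_L$ of $H$. Here we apply Lemma 1 to $Z(\hat H_L)^{\sigma,\circ}$. The inducing character is tempered up to a positive character of $H_L(\mathbb R)$. That twist transfers to a twist by a positive character of $L(\mathbb R)\rtimes\langle a\rangle$, which does not affect $\mathrm{wh}$.

*Step 2: polynomiality.* Put $X=X^*(T_H)=X^*(T)^a$. We claim that $p(\nu)=f(\Theta(\nu))$ is a polynomial on $X$, for every coherent family $\Theta(\nu)$ of stable characters. The argument is the familiar one for invariants of coherent families.

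By triangularity of highest weights, the functions (5) attached to algebraic representations of $G\rtimes\langle a\rangle$ span $R=\mathbb C[X]^{\Omega^a}$. Their value at $1\in T_H$ is the trace of $a$. So (W2) gives
$$f(\Theta\cdot E)=f(\Theta)E(1)\qquad(E\in R).$$
Thus $p$, viewed as a functional on $\mathbb C[X]$, kills the ideal generated by the elements $E-E(1)$. The zero set of this ideal is the orbit $\Omega^a\cdot1=\{1\}$. Hence $p$ kills a power of the augmentation ideal, so it is a polynomial.

*Step 3: $H$ is not a torus.* By Step 1 we may assume that $\varphi_1$ is discrete. Since $H_1$ has simply connected derived group, there is a finite-dimensional representation of $H_1(\mathbb R)$ with highest weight $\chi_1$. It is an algebraic representation twisted by a character. Let $E(\nu)$ be its coherent family, given by Weyl's formula.

For dominant $\nu$ in the root lattice of $H$, Zuckerman's formula in its stable form [AJ, §8] is
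$$E(\nu)=(-1)^{q(H)}S\Theta(\nu)+\sum_k c_k\,\Sigma_k(\nu).\tag{7}$$
Here $S\Theta(\nu)$ is a tempered stable discrete series character, with $S\Theta(0)=S\Theta_{\varphi_1}$. The $\Sigma_k(\nu)$ are properly induced stable standard characters. The finitely many integers $c_k$ do not depend on $\nu$.

We know that $|f(S\Theta(\nu))|=1$ and $f(\Sigma_k(\nu))=1$. So the polynomial $f(E(\nu))$ is bounded on the dominant cone of the root lattice, and hence constant on that lattice.

Let $\alpha$ be a simple root of $H$, and put $m=\langle d\chi_1+\rho_H,\alpha^\vee\rangle\in\mathbb Z$. Weyl's formula gives $E(-m\alpha)=-E(0)$. The constant is therefore $0$, and (7) gives
$$0=(-1)^{q(H)}\omega(\varphi,a)+\sum_kc_k.$$

Now take the dimension of the Whittaker space for $H_1$ in (7). It is $0$ for $E(0)$, and $1$ for each stable standard character by (T1) and (W3). Thus $0=(-1)^{q(H)}+\sum_kc_k$, and $\omega(\varphi,a)=1$.

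*Step 4: if $H$ is a torus, then $G$ has type $A_1^n$.* Write $s=u\rtimes a^{-1}$. For a root $\alpha$ of $\hat G$, let $N\alpha$ again be its orbit sum. Since $C$ is central, $\theta N\alpha=-N\alpha$. The image of $u^{-1}\theta(u)$ lies in $(1-a^{-1})\hat T$, so $N\alpha(u)=\pm1$.

An indivisible restricted root occurs in $\hat H$ when $N\alpha(u)=1$, and a divisible one occurs when $N\alpha(u)=-1$ [KS1, §1.3]. A restricted root and its double have the same orbit sum, so one of them would occur. Hence there are no divisible restricted roots, and $N\alpha(u)=-1$ for all $\alpha$.

The $N\alpha$ then form the coroot system of $G_{\rm sc}^a$ [KS2, §3.5]. No two of them sum to a third, since all take the value $-1$ on $u$. So $G_{\rm sc}^a$ has only factors of type $A_1$. As there are no divisible restricted roots, the same is true of $G_{\rm sc}$ [KS2, §3.1].

*Step 5: type $A_1^n$.* The polynomial $k\mapsto f(\chi_1\cdot(2\rho)^k)$ has absolute value $1$ on $\mathbb Z$, so it is constant. We may therefore replace $\varphi$ by $\varphi^\natural$.

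The group $G_{\rm sc}(\mathbb R)$ is a product of copies of $SL_2(\mathbb R)$ and $SL_2(\mathbb C)$, and $\eta$ is the diagonal map. A matrix calculation shows that (3) equals $1$, so $\iota=1$. The hypercocycle of $1\rtimes a$ for $x=1$ is trivial, so $Q_1^\natural(1\rtimes a,s^{-1})=\kappa(a)$. By (F2) and Lemma 5, $a$ fixes the vector $v\in I(B,Q_1^\natural)$. It remains to find a Whittaker functional that is nonzero on $v$.

The vector $v$ generates an irreducible direct summand for $G_{\rm sc}(\mathbb R)$, and it is a pure tensor in that summand. So we can treat one factor at a time. Use homogeneous functions of a row vector $(y_1,y_2)$. The function $y_1+iy_2$ is a highest weight vector for $B$.

For $SL_2(\mathbb R)$ we have $v=(y_1-iy_2)^{-m}$ with $m\ge2$. Its Jacquet integral is
$$\int_{\mathbb R}(1-iy)^{-m}e^{-2\pi iy}\,dy=\frac{(2\pi)^me^{-2\pi}}{\Gamma(m)}\ne0.$$

For $SL_2(\mathbb C)$ we have $v=(y_1+iy_2)^k(|y_1|^2+|y_2|^2)^{-b}$, with $k\ge1$ and $b=1+k/2$. Write $(1+|y|^2)^{-b}$ as a Gamma integral and evaluate the resulting Gaussian integral. For large $b$ this gives
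$$\int_{\mathbb C}\frac{(1+iy)^k}{(1+|y|^2)^{b}}\,e^{-2\pi i(y+\bar y)}\,dy=\frac{\pi}{\Gamma(b)}\int_0^\infty t^{b-2}\Big(1+\frac{2\pi}{t}\Big)^ke^{-t-4\pi^2/t}\,dt.$$
The right side is entire in $b$ and positive at $b=1+k/2$.

So $I(B,Q_1^\natural)$ is the generic member of its packet, and its Whittaker functional is nonzero on an $a$-fixed vector. Hence $\omega(\varphi,a)=1$. The case $n=0$ starts the induction. ∎

## 9. Nontempered parameters

It remains to prove (a) for arbitrary $\varphi$. Write canonically $\varphi(w)=\varphi_t(w)|w|^\nu$, where $\varphi_t$ is tempered and $\nu$ is a real cocharacter commuting with it. Conjugate $\nu$ to be dominant. Let $L$ be the standard Levi subgroup dual to its centralizer, let $A_\nu$ be its stabilizer in $A$, and put $\tilde L=L\rtimes A_\nu$.

An element centralizing $\varphi$ fixes $\nu$, so $\tilde S_\varphi$ is the group attached to $\varphi_t$ and $\tilde L$. The packet is empty unless $[z]$ comes from $L$, so assume $z\in Z^1(L)$. Then $\Pi_\varphi(G_z)$ consists of the Langlands quotients $J(\pi,\nu)$ with $\pi\in\Pi_{\varphi_t}(L_z)$, and $r_{J(\pi,\nu)}=r_\pi$.

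By uniqueness of Langlands data, an element of $\tilde G_z(\mathbb R)$ carries $J(\pi,\nu)$ to $J(\pi',\nu)$ exactly when it lies in $G_z(\mathbb R)\,l$ for some $l\in\tilde L_z(\mathbb R)$ carrying $\pi$ to $\pi'$. Formation of the Langlands quotient is functorial, so it extends to representations of $\tilde L_z(\mathbb R)$. By Clifford theory,
$$\tilde\pi\mapsto\mathrm{Ind}_{G_z(\mathbb R)\tilde L_z(\mathbb R)}^{\tilde G_z(\mathbb R)}J(\tilde\pi,\nu)$$
is a bijection $\Pi_{\varphi_t}(\tilde L_z)\to\Pi_\varphi(\tilde G_z)$ that preserves multiplicities. Part (a) now follows from the tempered case for $\tilde L$. This completes the proof of the Main Theorem. ∎
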